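\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MO}{\mathrm{MO}_2}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}

\title[Undecidability of orthomodular logic]{An Adian--Rabin construction for orthomodular lattices, and the undecidability of orthomodular logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two terms built from meet, join and orthocomplement, do they agree in every orthomodular lattice? For Boolean algebras, and for general ortholattices, an algorithm answers the corresponding question. We prove that no algorithm does so for orthomodular lattices, even for terms in three variables. Equivalently, orthomodular quantum logic is undecidable. We also show that the variety of orthomodular lattices is not generated by its finite members, or by its members of finite height. Both results come from an embedding theorem: every finitely presented orthomodular lattice embeds in an interval of the free one on three generators. The main tool is a lattice version of the Adian--Rabin construction that van Dobben de Bruyn and Slofstra introduced for solution groups.
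\end{abstract}

\maketitle

\section{Introduction}

An orthomodular lattice is an algebraic model for the yes-or-no propositions about a quantum system. The motivating example is the lattice of closed subspaces of a Hilbert space. The equations that hold in all orthomodular lattices make up the propositional calculus known as orthomodular logic.

Whether an algorithm can recognize these equations is a long-standing open question, also known as the word problem for free orthomodular lattices; see \cite{Goldblatt,Kalmbach,Bruns-Harding}, and more recently \cite{Fussner-StJohn}. There are positive answers for neighbouring classes. Without the orthomodular law, the equational theory is decidable and has the finite model property \cite{Bruns,Goldblatt}. The equations that hold in the subspace lattices of all finite-dimensional Hilbert spaces are also decidable \cite{Herrmann}. The known negative results concern implications between equations in smaller classes. Roddy \cite{Roddy} showed that the word problem for finitely presented modular ortholattices is unsolvable, and Fritz \cite{Fritz} showed that implications are undecidable in Hilbert lattices. Their arguments use modularity or linear algebra. As far as we know, the word problem for finitely presented orthomodular lattices has also remained open.

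Our first main result answers the question.

\begin{theorem}\label{thm:main}
It is undecidable (RE-complete) to determine whether a given equation holds in all orthomodular lattices. This remains true for equations in three variables.
\end{theorem}

The free orthomodular lattice on two generators has $96$ elements \cite{Kalmbach}, so three variables is best possible. Theorem~\ref{thm:main} implies that the variety is not generated by its finite members, which was also an open question \cite{Bruns-Harding}. We prove a stronger statement directly.

\begin{theorem}\label{thm:main2}
There is an equation in three variables that holds in every orthomodular lattice without infinite chains, but fails in some orthomodular lattice.
\end{theorem}

Both theorems rest on the following way of turning implications into equations. We write $F_n$ for the free orthomodular lattice on $n$ generators.

\begin{theorem}\label{thm:embed}
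Every finitely presented orthomodular lattice is isomorphic to a subalgebra of an interval $[0,c]$ of $F_3$.
\end{theorem}

Our starting point is the Adian--Rabin construction of van Dobben de Bruyn and Slofstra \cite{Dobben-Slofstra}. They take a solution group and amalgamate it with many copies of a few fixed finite groups, one of them simple. When a chosen generator is non-trivial, the original group embeds in the result. When that generator is killed, the finite pieces pass its triviality along to every other generator.

We follow the same plan, pasting copies of a fixed $40$-element lattice onto a given orthomodular lattice $L$. Again $L$ embeds in the result, and the finite pieces govern how the vanishing of an element spreads. The new feature is that, as far as the generators of $L$ are concerned, it spreads in a \emph{bounded} number of steps. The bound even survives, up to an error term, when the relations of the finite pieces fail. A single term can therefore absorb every failure of the relations of $L$, and below the complement of that term the relations hold identically.

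The other ingredients have earlier sources as well. Using a glued lattice to pass from a finite presentation to a free algebra is the strategy of Freese's theorem that the word problem for free modular lattices is unsolvable \cite{Freese}. His proof depends on frames and modularity, which we do not have. Our two pasting lemmas are variants of constructions of Greechie \cite{Greechie-paste,Greechie-states}. To obtain a finitely presented orthomodular lattice with unsolvable word problem, we encode a group using two commuting families of maps that agree on one element. This is the argument by which Cleve, Liu and Slofstra \cite{Cleve-Liu-Slofstra} recover a solution group from a perfect strategy for a nonlocal game, and it is closely related to Mihailova's fibre product \cite{Mihailova}. Along the way, we obtain an Adian--Rabin theorem for orthomodular lattices.

\section{Pasted lattices}\label{sec:paste}

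This section contains the Adian--Rabin construction. We begin by fixing terminology; see \cite{Kalmbach} for background.

\begin{definition}
An \emph{ortholattice} is a bounded lattice with an order-reversing involution $a\mapsto a'$ such that $a\vee a'=1$. It is an \emph{orthomodular lattice} (OML) if
\[
a\le b \quad\Longrightarrow\quad b=a\vee(b\wedge a').
\]
Elements $a,b$ are \emph{orthogonal}, written $a\perp b$, if $a\le b'$. They \emph{commute} if $a=(a\wedge b)\vee(a\wedge b')$. The \emph{Sasaki projection} onto $a$ is the map
\[
\varphi_a(x)=a\wedge(a'\vee x).
\]
\end{definition}

Homomorphisms and subalgebras are taken with respect to $\wedge$, $\vee$, ${}'$, $0$ and $1$. We use the following standard facts about an OML. Commutation is symmetric, and comparable or orthogonal elements commute. The elements commuting with $c$ form a subalgebra. The interval $[0,c]$ is an OML with complement $x\mapsto x'\wedge c$, and $x\mapsto x\wedge c$ is a homomorphism from that subalgebra onto $[0,c]$. Any homomorphism $g$ restricts to a homomorphism $[0,c]\to[0,g(c)]$. Finally, $a=b$ if and only if $(a\vee b)\wedge(a\wedge b)'=0$, so every relation can be written in the form $r=0$.

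\begin{lemma}\label{lem:sasaki}
The following hold in every OML.
\begin{enumerate}[(a)]
\item The map $\varphi_a$ preserves $0$ and finite joins, and fixes every $x\le a$.
\item If $a$ and $b$ commute, then $\varphi_a\varphi_b=\varphi_{a\wedge b}$. In particular, $\varphi_a\varphi_b=\varphi_b\varphi_a=\varphi_a$ if $a\le b$, and $\varphi_a\varphi_b=0$ if $a\perp b$.
\item An element $x$ commutes with $a$ if and only if $\varphi_a(x)\le x$. In this case $\varphi_a(x)=a\wedge x$.
\item If $m\le e$ and $d=e\wedge m'$, then $\varphi_e(x)\vee d=\varphi_m(x)\vee d$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a)--(c) are classical \cite{Foulis,Kalmbach}. For (d), let $z=\varphi_e(x)\vee d$, so that $d\le z\le e$. By orthomodularity, $m=e\wedge d'$. Since $z$ commutes with $e$ and $d$, it commutes with $m$, and so $\varphi_m(z)=z\wedge m=z\wedge d'$. On the other hand, (a) and (b) give $\varphi_m(z)=\varphi_m\varphi_e(x)\vee\varphi_m(d)=\varphi_m(x)$. Hence $z=d\vee(z\wedge d')=d\vee\varphi_m(x)$.
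\end{proof}

We can now state what the construction achieves.

\begin{theorem}\label{thm:adianrabin}
Let $L$ be a non-trivial OML, and let $X\subseteq L$ be finite. Then there are an OML $M$, a free OML $F$ of finite rank, a homomorphism $h:F\to M$, and elements $\hat x\in F$ for $x\in X$, such that
\begin{enumerate}[(1)]
\item $L$ is a subalgebra of $M$,
\item $h(\hat x)=x$ for all $x\in X$, and
\item for every $w\in F$ with $h(w)=0$, there is an element $U\ge w$ of $F$ such that $h(U)=0$ and $U$ commutes with $\hat x$ for all $x\in X$.
\end{enumerate}
\end{theorem}

The obvious way to find $U$ is to close $w$ under joins and the maps $\varphi_{\hat x}$, but in general this process does not terminate. We force it to terminate by pasting in two specific finite lattices. The first is the six-element OML $\MO=\{0,p,p',q,q',1\}$, whose four middle elements are pairwise incomparable.

The second comes from a graph. Take vertices $r,s,t,v_1,\dots,v_{10}$, and call $r,s,t$ the \emph{terminals}. Put in the five triangles
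\[
\{v_1,v_2,v_3\},\quad \{s,v_3,v_4\},\quad \{v_4,v_5,v_6\},\quad \{v_2,v_7,v_8\},\quad \{v_8,v_9,v_{10}\}
\]
and the six further edges
\begin{equation}\label{eq:edges}
rv_1,\quad rv_9,\quad tv_5,\quad tv_8,\quad v_6v_7,\quad v_4v_{10}.
\end{equation}
For each edge in \eqref{eq:edges}, add a new vertex adjacent to its two ends. Let $\Gamma$ be the resulting graph on $19$ vertices.

\begin{lemma}\label{lem:graph}
In $\Gamma$, any two distinct vertices have at most one common neighbour, and every edge lies in a triangle. No two terminals are adjacent or have a common neighbour.
\end{lemma}

\begin{proof}
Before the six new vertices are added, the neighbourhoods are as follows.
\[
\begin{array}{c|l@{\qquad}c|l@{\qquad}c|l}
r & v_1,v_9 & v_3 & s,v_1,v_2,v_4 & v_7 & v_2,v_6,v_8\\
s & v_3,v_4 & v_4 & s,v_3,v_5,v_6,v_{10} & v_8 & t,v_2,v_7,v_9,v_{10}\\
t & v_5,v_8 & v_5 & t,v_4,v_6 & v_9 & r,v_8,v_{10}\\
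v_1 & r,v_2,v_3 & v_6 & v_4,v_5,v_7 & v_{10} & v_4,v_8,v_9\\
v_2 & v_1,v_3,v_7,v_8
\end{array}
\]
Any two of these lists share at most one entry, so there is no $4$-cycle. The two ends of each edge in \eqref{eq:edges} have disjoint lists, so the new vertices do not create a $4$-cycle either. The remaining claims can be read off directly.
\end{proof}

Let $K$ consist of $0$, $1$, an atom $v$ for each vertex $v$ of $\Gamma$, and a coatom $v'$ for each vertex $v$, with $u\le v'$ if and only if $u$ and $v$ are adjacent. By Lemma~\ref{lem:graph}, $K$ is an ortholattice, and $u\vee v=m'$ for every triangle $\{u,v,m\}$. The only non-trivial instances of the orthomodular law concern pairs $u\le v'$. If $m$ completes the edge $uv$ to a triangle, then
\begin{equation}\label{eq:om}
u\vee(v'\wedge u')=u\vee m=v'.
\end{equation}
So $K$ is an OML. This is a case of Greechie's loop lemma \cite{Greechie-states}.

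The next two lemmas attach $\MO$ and $K$ to an arbitrary OML.

\begin{lemma}\label{lem:pasteMO}
Let $N$ be an OML and let $0\ne a\in N$. Then $N$ is a subalgebra of an OML $N^+$ with atoms $p_a,q_a\notin N$ such that $p_a\vee q_a=a$ and $p_a\ne q_a'$. Every atom of $N$ other than $a$ is an atom of $N^+$. An element $y\in N$ is orthogonal to $p_a$ if and only if it is orthogonal to $a$.
\end{lemma}

\begin{proof}
Let $P$ be the product OML $[0,a']\times\MO$. Identify $(x,0)$ with $x\in N$ and $(x,1)$ with $x\vee a\in N$. By orthomodularity, this identifies $[0,a']\times\{0,1\}$ with the subalgebra $[0,a']\cup[a,1]$ of $N$. Let $N^+=N\cup P$, with the union of the two orders and of the two complementations. Explicitly, for $y\in N$ and $u,v\in\MO\setminus\{0,1\}$, we have
\begin{gather*}
y\le(x,u)\iff y\le x,\qquad (x,u)\le y\iff x\vee a\le y,\\
(x,u)\le(z,v)\iff u=v\text{ and }x\le z.
\end{gather*}
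A chain $(x,u)\le y\le(z,v)$ would give $a\le a'$, so it cannot occur. All other cases of transitivity are immediate. Thus $N^+$ is a poset with an order-reversing involution.

Two elements of $N$ have the same join in $N^+$ as in $N$. The remaining joins are
\begin{align*}
(x,u)\vee y&=\begin{cases}(x\vee y,u)& \text{if } y\le a',\\ x\vee y\vee a&\text{otherwise,}\end{cases}\\
(x,u)\vee(z,v)&=\begin{cases}(x\vee z,u)& \text{if } u=v,\\ x\vee z\vee a&\text{otherwise.}\end{cases}
\end{align*}
Hence $N^+$ is an ortholattice in which both $N$ and $P$ are subalgebras. Every comparable pair lies in $N$ or in $P$, so $N^+$ is orthomodular. Take $p_a=(0,p)$ and $q_a=(0,q)$. The stated properties follow from the description of the order.
\end{proof}

\begin{lemma}\label{lem:pasteK}
Let $N$ be an OML, and let $r,s,t$ be distinct, pairwise non-orthogonal atoms of $N$. Then $N$ is a subalgebra of an OML $N^+$ containing a copy of the vertex set of $\Gamma$, with terminals $r,s,t$, such that adjacent vertices are orthogonal and $u\vee v=m'$ for every triangle $\{u,v,m\}$. Every atom of $N$ other than $r',s',t'$ is an atom of $N^+$.
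\end{lemma}

\begin{proof}
Let $D=\{0,1,r,s,t,r',s',t'\}$. In both $N$ and $K$, the six middle elements of $D$ are distinct and pairwise incomparable. So we can form $N^+=N\cup K$ with $N\cap K=D$, and give it the union of the two orders and of the two complementations.

Transitivity could only fail for a chain $x<y<z$ with $y\in D$, where one of $x,z$ lies in $N\setminus D$ and the other in $K\setminus D$. But every element of $D$ is $0$, or $1$, or an atom of both lattices, or a coatom of both lattices. So there is no such chain, and $N^+$ is a poset with an order-reversing involution.

Next we show that incomparable elements $x,y$ have a join. Up to symmetry there are three cases.
\begin{enumerate}[(i)]
\item Suppose $x,y\in N$. If one of them is outside $D$, then all their common upper bounds lie in $N$. If both are in $D$, then their only common upper bound in $K$ is $1$, because terminals have no common neighbour. Either way, the join in $N$ is the join in $N^+$.
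\item Suppose $x\in K\setminus D$ and $y\in K$. All upper bounds of $x$ lie in $K$, so the join in $K$ is the join in $N^+$.
\item Suppose $x\in K\setminus D$ and $y\in N\setminus D$. All common upper bounds lie in $D$. The element $x$ lies below no terminal, and below at most one of $r',s',t'$. So the common upper bounds form a chain with one or two elements.
\end{enumerate}
Therefore $N^+$ is an ortholattice with $N$ as a subalgebra. Adjacent vertices are never both terminals, so (ii) gives $u\vee v=m'$ for every triangle. Each comparable pair lies in $N$ or in $K$, so the orthomodular law follows from the law in $N$ and from \eqref{eq:om}. Finally, the only elements of $N$ lying above an element of $K\setminus D$ are among $r',s',t'$ and $1$.
\end{proof}

We now assemble the objects in Theorem~\ref{thm:adianrabin}. If $0\in X$, we can set $\hat 0=0$, so we assume that the elements of $X$ are non-zero.

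\begin{construction}\label{con:main}
Starting from $L$, apply Lemma~\ref{lem:pasteMO} once for each $x\in X$, and let $T=\{p_x,q_x:x\in X\}$. Apply the lemma one more time with $a=1$, and call its first new atom $o$. The elements of $T\cup\{o\}$ are now distinct atoms, and $o$ is orthogonal to no element of $T$. None of these atoms is the complement of another, since each step creates its atoms outside the previous lattice and $p_x\ne q_x'$.

For every ordered pair $(p,q)$ of distinct non-orthogonal elements of $T$, apply Lemma~\ref{lem:pasteK} twice, with terminals
\[
(r,s,t)=(p,o,q)\qquad\text{and}\qquad(r,s,t)=(o,p,q).
\]
The elements of $T\cup\{o\}$ remain atoms after each step, so the lemma continues to apply. Let $M$ be the final OML. Let $V\subseteq M$ consist of $T\cup\{o\}$ and the vertices of all the copies of $\Gamma$.

Let $F$ be the free OML on generators $\xi_v$, $v\in V$, and define $h:F\to M$ by $h(\xi_v)=v$. For $v\in V$ and $x\in X$, set
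\[
\hat v=\xi_v\wedge\bigwedge_{u\in V,\ u\perp v}\xi_u'
\qquad\text{and}\qquad
\hat x=\hat p_x\vee\hat q_x .
\]
\end{construction}

The definition of $\hat v$ is the usual device for removing orthogonality hypotheses. We have $h(\hat v)=v$ and $h(\hat x)=x$. Moreover, if $u,v\in V$ are orthogonal in $M$, then $\hat u\le\xi_u$ and $\hat v\le\xi_u'$, so $\hat u\perp\hat v$ in $F$. The other relations of $M$ need not hold in $F$, and we track their failure as follows.

Let $I=h^{-1}(0)$. This set is closed under finite joins and under all Sasaki projections of $F$. For maps $\alpha,\beta:F\to F$, write $\alpha\approx\beta$ if there is an $E\in I$ such that
\[
\alpha(y)\vee E=\beta(y)\vee E\qquad\text{for all }y\in F.
\]
It is essential that $E$ does not depend on $y$. The relation $\approx$ is an equivalence relation. It is preserved when both maps are preceded by the same map. It is also preserved when both are followed by $\varphi_a$, since we can replace $E$ by $\varphi_a(E)$. For $u_1,\dots,u_k\in V$, we write
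\[
[u_1,\dots,u_k]=\varphi_{\hat u_k}\circ\dots\circ\varphi_{\hat u_1}.
\]
Thus a relation $\approx$ between two bracketed words can be applied inside any longer word.

\begin{lemma}\label{lem:triangle}
Let $\{f,m,g\}$ be a triangle in one of the copies of $\Gamma$. If $u$ is a neighbour of $f$ and $v$ is a neighbour of $g$, then $[u,m,v]\approx[u,v]$.
\end{lemma}

\begin{proof}
Let $e=\hat f'\wedge\hat g'$. We have $\hat u\le\hat f'$ and $\hat v\le\hat g'$. Also, $\hat f'$ commutes with $\hat g'$, because $\hat f\perp\hat g$. By Lemma~\ref{lem:sasaki}(b),
\[
\varphi_{\hat v}\varphi_{\hat u}=\varphi_{\hat v}\varphi_{\hat g'}\varphi_{\hat f'}\varphi_{\hat u}=\varphi_{\hat v}\varphi_e\varphi_{\hat u}.
\]
Now $\hat m\le e$ and $h(e)=(f\vee g)'=m$, so $d=e\wedge\hat m'$ lies in $I$. Lemma~\ref{lem:sasaki}(d) gives $\varphi_e\approx\varphi_{\hat m}$, and the result follows.
\end{proof}

The graph $\Gamma$ was designed to make the next calculation work while keeping its terminals far apart.

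\begin{lemma}\label{lem:shortcut}
If $(r,s,t)$ are the terminals of one of the copies of $\Gamma$, then $[r,s,t]\approx[r,t]$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:triangle} seven times. Each line shows the triangle $(f,m,g)$ being used. The vertex $m$ is inserted or deleted between a neighbour of $f$ on its left and a neighbour of $g$ on its right.
\begin{align*}
[r,s,t]&\approx[r,v_2,s,t] && (v_1,v_2,v_3)\\
&\approx[r,v_2,s,v_6,t] && (v_4,v_6,v_5)\\
&\approx[r,v_2,v_6,t] && (v_3,s,v_4)\\
&\approx[r,v_{10},v_2,v_6,t] && (v_9,v_{10},v_8)\\
&\approx[r,v_{10},v_6,t] && (v_8,v_2,v_7)\\
&\approx[r,v_{10},t] && (v_4,v_6,v_5)\\
&\approx[r,t] && (v_9,v_{10},v_8).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adianrabin}]
Parts (1) and (2) hold by Construction~\ref{con:main}. For (3), consider the finite set of maps
\[
\mcW=\{\id\}\cup\{[p]:p\in T\}\cup\{[p_0,o,p]:p_0,p\in T\}.
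\]
We claim that for $\alpha\in\mcW$ and $q\in T$, the map $\varphi_{\hat q}\alpha$ is either zero or equivalent under $\approx$ to a member of $\mcW$. This is clear if $\alpha=\id$. Otherwise $\alpha=[p]$ or $\alpha=[p_0,o,p]$. If $p=q$, then $\varphi_{\hat q}\alpha=\alpha$. If $p\perp q$, then $\hat p\perp\hat q$, so $\varphi_{\hat q}\alpha=0$. In the remaining case, $M$ contains copies of $\Gamma$ with terminals $(p,o,q)$ and $(o,p,q)$, and Lemma~\ref{lem:shortcut} gives
\[
[p,q]\approx[p,o,q]\qquad\text{and}\qquad[p_0,o,p,q]\approx[p_0,o,q].
\]
This proves the claim.

Taking the join of the finitely many error terms, we obtain a single $E\in I$ such that
\begin{equation}\label{eq:closed}
\varphi_{\hat q}\alpha(y)\le E\vee\bigvee_{\beta\in\mcW}\beta(y)
\qquad\text{for all }\alpha\in\mcW,\ q\in T,\ y\in F.
\end{equation}
Given $w\in I$, set
\[
U=\bigvee_{\beta\in\mcW}\beta(E\vee w).
\]
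Then $U\in I$, and $U\ge E\vee w$ because $\id\in\mcW$. For $q\in T$, apply \eqref{eq:closed} with $y=E\vee w$ to get
\[
\varphi_{\hat q}(U)=\bigvee_{\alpha\in\mcW}\varphi_{\hat q}\alpha(E\vee w)\le E\vee U=U.
\]
By Lemma~\ref{lem:sasaki}(c), $U$ commutes with $\hat q$ for every $q\in T$. Hence it commutes with every $\hat x=\hat p_x\vee\hat q_x$.
\end{proof}

\section{Finitely presented orthomodular lattices}\label{sec:fp}

To apply Theorem~\ref{thm:adianrabin}, we need a presentation with unsolvable word problem. In this section we build one from a group. The soundness of the encoding uses only the fact that commuting elements have commuting Sasaki projections.

Let $G$ be a finitely presented group. By adding letters for inverses, we can choose a finite \emph{monoid} presentation of $G$, with generating set $S$ and relations $r=1$ for $r\in R$, where $R$ is a set of words over $S$.

\begin{definition}\label{def:LG}
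Take generators $\psi$, $a$, $a_*$, $b$, $b_*$, and $a_s,b_s$ for $s\in S$. Define maps
\[
A_s=\varphi_a\varphi_{a_*}\varphi_{a'}\varphi_{a_s}
\qquad\text{and}\qquad
B_s=\varphi_b\varphi_{b_*}\varphi_{b'}\varphi_{b_s}.
\]
For a word $u=s_1\cdots s_k$, let $A_u=A_{s_1}\cdots A_{s_k}$ and $B_u=B_{s_1}\cdots B_{s_k}$. Let $L(G)$ be the OML presented by these generators and the following relations:
\begin{enumerate}[(1)]
\item each of $a,a_*,a_s$ $(s\in S)$ commutes with each of $b,b_*,b_s$ $(s\in S)$,
\item $A_s(\psi)=B_s(\psi)$ for all $s\in S$, and
\item $A_r(\psi)=\psi$ for all $r\in R$.
\end{enumerate}
\end{definition}

In the language of nonlocal games, the $a$'s belong to Alice, the $b$'s belong to Bob, and $\psi$ is their shared state.

\begin{lemma}\label{lem:group}
For words $u,v$ over $S$, we have $A_u(\psi)=A_v(\psi)$ in $L(G)$ if and only if $u=v$ in $G$.
\end{lemma}

\begin{proof}
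By (1) and Lemma~\ref{lem:sasaki}(b), every $A_u$ commutes with every $B_v$. Let $\overline v$ denote the reverse of the word $v$. Then $A_v(\psi)=B_{\overline v}(\psi)$ by induction on length, since
\[
A_sA_v(\psi)=A_sB_{\overline v}(\psi)=B_{\overline v}A_s(\psi)=B_{\overline v}B_s(\psi).
\]
For $r\in R$, it follows that
\[
A_{urv}(\psi)=A_uA_rB_{\overline v}(\psi)=A_uB_{\overline v}A_r(\psi)=A_uB_{\overline v}(\psi)=A_{uv}(\psi).
\]
So $A_u(\psi)$ depends only on the element of $G$ represented by $u$.

For the converse, we interpret the generators in the OML of closed subspaces of $\ell^2(G)\otimes\C^2\otimes\C^2$. We identify closed subspaces with their orthogonal projections. In this lattice, $\varphi_P(x)$ is the closure of $Px$, and commuting projections are commuting elements. Define unitaries on $\ell^2(G)$ by $\lambda_s\delta_g=\delta_{sg}$ and $\rho_s\delta_g=\delta_{gs}$. Let
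\[
a=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
a_*=\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad
a_s=\frac12\begin{pmatrix}1&\lambda_s^*\\ \lambda_s&1\end{pmatrix}
\]
act on $\ell^2(G)$ and the first copy of $\C^2$. Define $b,b_*,b_s$ in the same way, using $\rho_s$ and the second copy of $\C^2$. Left and right translations commute, so (1) holds.

For $Z\subseteq G$, let $H_Z$ be the closed span of the vectors $\delta_g\otimes e_1\otimes e_1$ with $g\in Z$. On $H_G$, the operator $aa_*(1-a)a_s$ acts as $\frac14\lambda_s$. Similarly, $bb_*(1-b)b_s$ acts as $\frac14\rho_s$. Hence
\begin{equation}\label{eq:shift}
A_s(H_Z)=H_{sZ}\qquad\text{and}\qquad B_s(H_Z)=H_{Zs}.
\end{equation}
With $\psi=H_{\{1\}}$, relations (2) and (3) hold, and $A_u(\psi)=H_{\{u\}}$. These subspaces are distinct for distinct elements of $G$.
\end{proof}

By the Novikov--Boone theorem, there is a finitely presented group to whose word problem the halting problem many-one reduces \cite[Chapter~12]{Rotman}. Applying Lemma~\ref{lem:group} to this group gives:

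\begin{corollary}\label{cor:wordproblem}
There is a finitely presented OML whose word problem is RE-complete.
\end{corollary}

This also yields an analogue of the Adian--Rabin theorem \cite{Adyan,Rabin}. Call an isomorphism-invariant property $(P)$ of finitely presented OMLs a \emph{Markov property} if there are finitely presented OMLs $L_+$ and $L_-$ such that $L_+$ has $(P)$, and $L_-$ does not embed in an interval $[0,c]$ of any finitely presented OML with $(P)$.

\begin{corollary}\label{cor:markov}
For every Markov property $(P)$, it is undecidable (RE-hard) to determine whether a finitely presented OML has $(P)$.
\end{corollary}

\begin{proof}
Let $L_0$ be the OML from Corollary~\ref{cor:wordproblem}, and let $\tau$ be a term in its generators. Define $L_\tau$ by taking the disjoint union of the presentations of $L_0$ and $L_-$, and adding a generator $z$ with relations $\tau\vee z=\tau\vee z'=1$. If $\tau=0$ in $L_0$, then $z=z'=1$, so $L_\tau$ is trivial. Suppose $\tau\ne0$. Then the relations hold in the horizontal sum of $L_0$, $L_-$ and $\{0,z,z',1\}$, which is the OML obtained by identifying their bottom elements and their top elements. (Note that $L_-$ is non-trivial, since it does not embed in the interval $[0,0]$ of $L_+$.) So $L_-$ embeds in $L_\tau$.

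Consequently $L_+\times L_\tau$ has $(P)$ if and only if $\tau=0$ in $L_0$. A presentation of this product is computable from $\tau$. Take the generators of both factors and a new generator $c$. Require the generators of the first factor to lie below $c$, and those of the second to lie below $c'$. Then replace each relation $r=0$ of the first factor by $r\wedge c=0$, and each relation $r=0$ of the second by $r\wedge c'=0$.
\end{proof}

\begin{example}
Being trivial, Boolean, modular or finite is a Markov property, with $L_+$ the trivial OML. For the first three we can take $L_-=K$. This lattice is not modular, since it has height three and contains two atoms with join $1$. For finiteness we can take $L_-=L(\Z)$, which is infinite by Lemma~\ref{lem:group}.
\end{example}

\section{Free orthomodular lattices}\label{sec:free}

We now combine the previous two sections to prove the theorems in the introduction. To bring the number of variables down to three, we use Harding's theorem that the free OML on countably many generators is isomorphic to a subalgebra of $F_3$ \cite{Harding}. That theorem is needed for nothing else.

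\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Let $L$ have a finite generating set $X$ and defining relations $r_1(X)=\dots=r_k(X)=0$. If $L$ is trivial, take $c=0$. Otherwise, let $M$, $F$, $h$ and $\hat X=(\hat x)_{x\in X}$ be given by Theorem~\ref{thm:adianrabin}, and put
\[
w=r_1(\hat X)\vee\dots\vee r_k(\hat X)\in F.
\]
Since $L$ is a subalgebra of $M$, we have $h(w)=0$. Choose $U$ as in part (3) of that theorem, and let $c=U'$.

Every $\hat x$ commutes with $c$. So $y\mapsto y\wedge c$ is a homomorphism from the subalgebra generated by $\hat X$ to $[0,c]$. It sends each $r_j(\hat X)$ to $0$, because $r_j(\hat X)\le U$. Therefore there is a homomorphism
\[
\iota:L\to[0,c],\qquad \iota(x)=\hat x\wedge c\quad(x\in X).
\]
Since $h(c)=1$, the map $h$ restricts to a homomorphism $[0,c]\to M$, and $h(\iota(x))=x$ for all $x\in X$. Thus $h\circ\iota$ is the inclusion of $L$ in $M$, so $\iota$ is injective.

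Finally, Harding's theorem gives an embedding $j:F\to F_3$, which restricts to an embedding $[0,c]\to[0,j(c)]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The variety of OMLs is defined by finitely many equations, so its equational theory is in RE. For hardness, let $L$ be the OML from Corollary~\ref{cor:wordproblem}, with generating set $X$. Let $\iota:L\to[0,c]\subseteq F_3$ be an embedding. Fix terms in three variables representing $c$ and the finitely many elements $\iota(x)$, $x\in X$.

Given a term $\tau$ in $X$, we can compute a term $\tau^\iota$ representing $\iota(\tau)$. We substitute $\iota(x)$ for $x$ and $c$ for $1$, and replace each complement $y'$ by $y'\wedge c$. Now $\sigma=\tau$ in $L$ if and only if $\sigma^\iota=\tau^\iota$ in $F_3$. The latter says that the equation $\sigma^\iota=\tau^\iota$ holds in every OML. So the word problem of $L$ many-one reduces to the three-variable equational theory.
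\end{proof}

A formula is a theorem of orthomodular logic exactly when it evaluates to $1$ in every OML. Since $\sigma=\tau$ is equivalent to $(\sigma\wedge\tau)\vee(\sigma'\wedge\tau')=1$, the set of theorems is RE-complete as well.

Theorem~\ref{thm:main2} does not need undecidability. It follows from the fact that a shift can move a subspace properly into itself.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Present $\Z$ as a monoid with generators $s,\bar s$ and relations $s\bar s=\bar ss=1$. Let $L$ be obtained from $L(\Z)$ by adding the relation $A_s(\psi)\le\psi$, and let $\tau=\psi\wedge A_s(\psi)'$.

In the Hilbert space from the proof of Lemma~\ref{lem:group}, interpret $\psi$ as $H_Z$, where $Z=\{s^n:n\ge0\}$. By \eqref{eq:shift}, all relations of $L$ hold, and $\tau$ becomes $H_{\{1\}}$. So $\tau\ne0$ in $L$.

On the other hand, let $f:L\to N$ be a homomorphism to an OML without infinite chains. The sequence $\psi\ge A_s(\psi)\ge A_s^2(\psi)\ge\cdots$ is decreasing, so $f(A_s^k(\psi))=f(A_s^{k+1}(\psi))$ for some $k$. Applying $A_{\bar s}^k$ in $N$ and using Lemma~\ref{lem:group}, we get $f(\psi)=f(A_s(\psi))$. Hence $f(\tau)=0$.

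Now take an embedding $\iota:L\to[0,c]\subseteq F_3$. Then $\iota(\tau)\ne0$, so the equation $\tau^\iota=0$ fails in $F_3$. Let $g:F_3\to N$ be any homomorphism to an OML without infinite chains. Then $g\circ\iota$ is a homomorphism from $L$ to the OML $[0,g(c)]$, which also has no infinite chains. By the previous paragraph, $g(\iota(\tau))=0$. So $\tau^\iota=0$ holds in $N$.
\end{proof}

The models in Section~\ref{sec:fp} are Hilbert lattices, but the pasted lattices of Section~\ref{sec:paste} need not embed in a Hilbert lattice or in a modular one. Our results therefore do not decide whether the equational theory of an infinite-dimensional Hilbert lattice is decidable, or that of modular ortholattices. We also do not know whether the equational theory of the finite OMLs is decidable.

\end{document}
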